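\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\G}{{\Gamma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qi}{{\mathbf i}}
\newcommand{\qj}{{\mathbf j}}
\newcommand{\qk}{{\mathbf k}}
\newcommand{\fg}{{\mathfrak g}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
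\DeclareMathOperator{\diag}{diag}

\title{Universality of $\SU(r)$-character varieties of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any given $r\geq 2$, every compact real algebraic set is homeomorphic to a union of connected components of the $\SU(r)$-character variety of a hyperbolic knot in $S^3$. We determine exactly which spaces occur as components made of irreducible representations. We also construct a single hyperbolic knot for which all of these spaces occur as $r$ varies. Every closed manifold is then a component, and every finite complex a retract, of one of the unitary character varieties of this knot. The main tool is a surgery that creates a positive definite obstruction to deforming unitary representations, in all ranks at once.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

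For a finitely generated group $\G$, write $R(\G,G)$ for the space of homomorphisms from $\G$ to a Lie group $G$. We are concerned with the character varieties
$$
 \cY_r(\G)=R(\G,\SU(r))/\SU(r)\ \subset\ \cX_r(\G)=R(\G,\SL(r,\CC))/\!\!/\SL(r,\CC),
$$
and with the open subset $\cY_r^*(\G)\subset \cY_r(\G)$ of irreducible representations. Our main case is the group $\G_K=\pi_1(S^3-K)$ of a knot $K\subset S^3$.

These spaces have been computed for some families of knots in low rank. The $\SU(2)$-character varieties of torus knots and two-bridge knots were studied by Klassen \cite{Kl} and Burde \cite{Bu}. The varieties $\cX_3$ and $\cX_4$ of torus knots are treated in \cite{MP,GPM}, and $\cX_3$ of the figure eight knot in \cite{HMP}. Gonz\'alez-Prieto, Mart\'inez and Mu\~noz \cite{GMM} described $\cY_3$ for all torus knots. For the $(2,m)$-torus knots they showed that it is simply connected, has torsion-free homology, and is homotopy equivalent to $\cX_3$ (see \cite{FL} for the general comparison problem). They also point out how little is known about $\cY_r(\G_K)$ when $r\geq 3$. This leaves a basic question: which spaces can the unitary character varieties of a knot be made of?

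For other classes of groups, such questions are answered by universality theorems in the style of Mn\"ev \cite{Mn}. Kapovich and Millson proved them for Artin and Coxeter groups \cite{KM1}, and Rapinchuk for Kazhdan groups \cite{Ra}. The closest earlier result is \cite{KM2}: up to a smooth factor, every germ of a scheme over $\mathbb Q$ at a rational point occurs in the $\SL(2,\CC)$-character scheme of a closed $3$-manifold. That theorem is local, and its manifolds are not orientable. For knots, components of large dimension are constructed in \cite{PP,CPY}.

Here we answer the question for components made of irreducible representations. Call a space an \emph{algebraic compactum} if it is homeomorphic to a non-empty compact open subset of a real algebraic set, that is, to a compact union of connected components of such a set. Non-empty compact real algebraic sets and closed smooth manifolds are examples. Section \ref{sec:rep} collects preliminaries and shows that no other spaces can occur. The converse is proved in Section \ref{sec:fixed}.

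\begin{thm*}
Fix $r\geq 2$. A non-empty space $Z$ is an algebraic compactum if and only if there is a hyperbolic knot $K\subset S^3$ such that $Z$ is homeomorphic to a union of connected components of $\cY_r(\G_K)$ consisting of irreducible representations.
\end{thm*}

No stabilizing factor is needed, and no condition is imposed on the meridian. The statement has no complex analogue. By a theorem of Thurston \cite[Proposition 3.2.1]{CS}, an irreducible character is never isolated in $\cX_2(\G_K)$, whereas we may take $Z$ to be a point.

Our construction does not depend on the rank. This allows us to prove in Section \ref{sec:all} that one knot suffices.

\begin{thm*}
There is a hyperbolic knot $K\subset S^3$ such that every algebraic compactum is homeomorphic to a union of connected components of $\cY_r(\G_K)$, for infinitely many $r$.
\end{thm*}

We deduce this from the following result, which places all the irreducible finite-dimensional unitary representations of a perfect group among those of a knot group.

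\begin{thm*}
For every finitely presented perfect group $\Theta$ there is a hyperbolic knot $K\subset S^3$ such that, for all $n\geq 1$, the space $\cY^*_n(\Theta)$ is homeomorphic to an open subset of $\cY^*_{2n}(\G_K)$.
\end{thm*}

The main work is done in Section \ref{sec:rigidity}. Given an epimorphism from a knot group onto a group $\G$, we modify the knot so that the unitary representations close to suitable representations of $\G$ still factor through $\G$. A satellite operation with the trefoil creates a $2$-cycle with twisted coefficients. The second order obstruction to leaving $R(\G,\SU(r))$, evaluated on this cycle, is a quadratic form. We make this form positive definite by Borromean surgeries.

Several ingredients are classical. The surgery is due to Matveev \cite{Ma}, and we use it as an infection by a string link, as in \cite{CFT}. Quadratic obstructions to deforming representations are studied in \cite{GM}. Hyperbolicity comes from Kawauchi's imitations \cite{Ka1,Ka2}. The encoding of equations in Section \ref{sec:linkages} is von Staudt's, and the idea of expressing it through elements of finite order is taken from \cite{KM1}. Consequences for homology and homotopy are drawn in Section \ref{sec:homology}.

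\section{$\SU(r)$-representation varieties of knots}\label{sec:rep}

The space $R(\G,\SU(r))$ is a compact real algebraic set, on which $\U(r)$ and $\SU(r)$ have the same orbits. An epimorphism $\G'\to\G$ identifies it with a closed invariant subset of $R(\G',\SU(r))$.

If $\G$ is finite, or more generally has property (T), then any unitary representation close to a given one is conjugate to it by a matrix close to the identity. Indeed, $H^1$ with unitary coefficients vanishes \cite[Chapter 2]{BHV}, so Weil's theorem \cite{We} applies. We refer to this as \emph{local rigidity}. We shall also use the following three results.

\begin{itemize}
\item A finitely generated group which is the normal closure of one element is a quotient of a knot group (Gonz\'alez-Acu\~na \cite{GA}, Johnson \cite{Jo}).
\item For every knot $K\subset S^3$ there are a hyperbolic knot $K^*\subset S^3$ and an epimorphism $\G_{K^*}\to\G_K$ with perfect kernel (Kawauchi). Hyperbolic imitations of $(S^3,K)$ exist by \cite{Ka2}, and imitation maps induce such epimorphisms by \cite{Ka1}.
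\item Every real algebraic set is homeomorphic to one defined over a real number field (Parusi\'nski and Rond \cite{PR}).
\end{itemize}

In the last statement, replace a primitive element of the number field by a new variable, subject to its minimal polynomial. This shows that every algebraic compactum is homeomorphic to a compact open subset of the real zero set of finitely many polynomials with integer coefficients.

\begin{lem}\label{lem:perfect}
Let $\G'\to\G$ be an epimorphism of finitely presented groups with perfect kernel. Then $R(\G,\U(r))$ is open in $R(\G',\U(r))$, and likewise for $\SU(r)$. In particular, the trivial representation of a finitely presented perfect group is isolated.
\end{lem}

\begin{proof}
Let $\kappa_1,\ldots,\kappa_s$ normally generate the kernel, and put $\epsilon(\rho)=\max_i\|\rho(\kappa_i)-1\|$ in the operator norm. Each $\kappa_i$ is a product of commutators of products of conjugates of the $\kappa_j^{\pm1}$. Unitary matrices satisfy $\|ABA^{-1}B^{-1}-1\|\leq 2\|A-1\|\,\|B-1\|$. Hence $\epsilon(\rho)\leq c\,\epsilon(\rho)^2$ for a constant $c$, and so $\epsilon(\rho)=0$ whenever $\epsilon(\rho)<1/c$.
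\end{proof}

\begin{prop}\label{prop:necessary}
Let $\G$ be finitely generated. A non-empty union of connected components of $\cY_r(\G)$ contained in $\cY_r^*(\G)$ is an algebraic compactum.
\end{prop}

\begin{proof}
The equations $\tr\rho(\gamma^{-1})=\overline{\tr\rho(\gamma)}$, for $\gamma\in\G$, define a real algebraic subset $V\subset\cX_r(\G)$ containing $\cY_r(\G)$. Let $\rho_0$ be unitary and irreducible. A point of $V$ close to $[\rho_0]$ is represented by an irreducible $\rho$ close to $\rho_0$ and isomorphic to its conjugate dual. By Schur's lemma, the $\rho$-invariant hermitian forms make up a real line. This line depends continuously on $\rho$, so it contains a positive definite form. Thus $\cY_r^*(\G)$ is open in $V$. The given set is therefore open in $V$, and it is compact.
\end{proof}

\section{Unitary rigidity by surgery}\label{sec:rigidity}

We identify $\SU(2)$ with the unit quaternions and $\mathfrak{su}(2)$ with the imaginary quaternions, by means of
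$$
 \qi=\begin{pmatrix} i&0\\0&-i\end{pmatrix},\qquad
 \qj=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \qk=\qi\qj .
$$
Set
$$
 \omega=\tfrac12(1+\qi+\qj+\qk),\qquad e=\exp(\pi\qi/6),\qquad a=\omega e\omega^{-1}=\exp(\pi\qj/6).
$$
Conjugation by $\omega$ acts as $\qi\mapsto\qj\mapsto\qk\mapsto\qi$.

Fix a binary icosahedral group $I\subset\SU(2)$ containing $Q_8=\la\qi,\qj\ra$ and $\omega$. It is perfect, and it is normally generated by any non-central element. The group $D=\la e,\qj\ra$ has order $24$ and contains $Q_8$, because $e^3=\qi$. Define
$$
 \Lambda=I*_{Q_8}D .
$$
This group has a standard representation on $\CC^2$. It is normally generated by $\qj$, since $e\qj e^{-1}\qj^{-1}=e^2$ and $e^3\in I$.

A \emph{framed group} is a finitely presented group $\G$, together with a homomorphism $\Lambda\to\G$, such that the image of $\qj$ normally generates $\G$. A representation $\G\to\SU(r)$ is \emph{framed} if its restriction to $\Lambda$ is $(\CC^2\otimes\CC^d)\oplus\CC^{r-2d}$ for some $d\geq1$, where $\Lambda$ acts trivially on $\CC^d$ and $\CC^{r-2d}$.

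\begin{thm}\label{thm:rigidity}
Let $\G$ be a framed group. There are a hyperbolic knot $K\subset S^3$ and an epimorphism $\G_K\to\G$ with the following property. For every $r$ and every irreducible framed representation $\rho_0:\G\to\SU(r)$, the set $R(\G,\SU(r))$ is a neighbourhood of $\rho_0$ in $R(\G_K,\SU(r))$.
\end{thm}

The proof takes up the rest of the section. Given a framed representation $\rho_0$, we let $\G$ act on $\fg=\mathfrak{su}(r)$ by $\Ad\rho_0$, and we use the invariant inner product $\la A,B\ra=-\tr(AB)$. For $u\in\mathfrak{su}(2)$ and a hermitian $d\times d$ matrix $X$, we regard $u\otimes X$ as an element of $\fg$ which is zero on $\CC^{r-2d}$. Put $y=\qj\otimes1$. Then
\begin{equation}\label{eq:exp}
 \rho_0(\qj)=\exp(\pi y/2),\qquad \rho_0(a)=\exp(\pi y/6).
\end{equation}

\subsection{A twisted cycle}\label{sec:cycle}

Choose a knot $K_0$ and an epimorphism $\G_{K_0}\to\G$. Take a loop $\eta$ in $S^3-K_0$ whose class maps to $e$. After crossing changes of $\eta$ with itself, we may assume that $\eta$ is unknotted in $S^3$.

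Replace a tubular neighbourhood of $\eta$ by the exterior $T$ of the trefoil, gluing the meridian of the trefoil to the longitude of $\eta$, and the longitude of the trefoil to the meridian of $\eta$. This is the usual satellite operation. The result is $S^3$, and $K_0$ becomes a knot $K_1$, whose exterior $E_1$ contains $T$.

Substituting $\sigma_1=e$ and $\sigma_2=xe$ in the braid relation gives
\begin{equation}\label{eq:relator}
 \pi_1(T)=\la e,x\mid \xi\ra,\qquad \xi=x\cdot e^2xe^{-2}\cdot ex^{-1}e^{-1}.
\end{equation}
Here $e$ also denotes the meridian of the trefoil. The quotient of $\G_{K_1}$ by the normal closure of $x$ is $\G_{K_0}$. So we have an epimorphism $\G_{K_1}\to\G$ with $e\mapsto e$ and $x\mapsto 1$. Its kernel $N$ is normally generated by $x$ and by finitely many elements $\kappa_1,\ldots,\kappa_s$, which we represent by loops missing the interior of $T$.

The presentation complex of \eqref{eq:relator} and the manifold $T$ are both aspherical. We fix a homotopy equivalence from the former to the latter, and call $\Delta$ the resulting singular $2$-cell.

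Let $W=\RR\qj\oplus\RR\qk$. We view it as a local system on $T$, where $x$ acts trivially and $e$ acts by $\Ad e$, the rotation through $\pi/3$. After setting $x=1$, the Fox derivatives of $\xi$ are $0$ and $1-e+e^2$. Both vanish on $W$, while $e-1$ is invertible on $W$. Therefore
$$
 H_2(T;W)=\Delta\otimes W,\qquad H_1(T;W)=x\otimes W,\qquad H_*(\partial T;W)=0 .
$$
By Poincar\'e duality, the intersection pairing between the first two groups is perfect. Hence there is $u_0\in W$ such that
\begin{equation}\label{eq:u0}
 (\Delta\otimes u_0)\cdot(x\otimes w)=\la\qj,w\ra\qquad\text{for all } w\in W .
\end{equation}
The vector $u_0$ depends only on the trefoil.

A homomorphism $v:N\to\fg$ will be called \emph{equivariant} if $v(g\ell g^{-1})=\Ad\rho_0(g)\,v(\ell)$ for all $g\in\G_{K_1}$ and $\ell\in N$.

\begin{lem}\label{lem:Y}
Let $\rho_0$ be framed, and put $y_0=u_0\otimes1$. Then $\Delta\otimes y_0$ is a $2$-cycle of $E_1$ with coefficients in $\fg$. The formula
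$$
 \la Y(\ell),w\ra=(\Delta\otimes y_0)\cdot(\ell\otimes w),\qquad \ell\in N,\ w\in\fg,
$$
defines an equivariant homomorphism $Y:N\to\fg$. It satisfies $Y(x)=y$ and $Y(\kappa_j)=Y(e^{12})=0$.
\end{lem}

\begin{proof}
Over $T$, the local system $W\otimes1$ is an orthogonal direct summand of $\fg$, and its metric is a multiple of that of $W$. So $\Delta\otimes y_0$ is a cycle, and \eqref{eq:u0} gives $Y(x)=y$.

A loop $\ell\in N$ has trivial holonomy, so $\ell\otimes w$ is a $1$-cycle. Its homology class is additive in $\ell$ and in $w$, and equals that of $g\ell g^{-1}\otimes\Ad\rho_0(g)w$. Thus $Y$ is an equivariant homomorphism. Finally, $\kappa_j$ and $e^{12}$ have representatives missing the interior of $T$, and the $2$-cycle can be pushed into that interior.
\end{proof}

\subsection{A positive quadratic form}\label{sec:form}

Lift $\qj,\omega,a$ to $\G_{K_1}$, keeping their names. Since $\G$ is framed, there are $g_1,\ldots,g_q\in\G_{K_1}$ such that the images of the $g_l\qj g_l^{-1}$ generate $\G$. Define the following elements of $N$:
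$$
 x_\pm=x\cdot\qj x^{\pm1}\qj^{-1},\qquad
 \cK=\{e^{12}\}\cup\{g_l^{-1}\kappa_jg_l \mid 1\leq j\leq s,\ 1\leq l\leq q\}.
$$
Consider the finite list of triples $(\ell_1,\ell_2,\ell_3)\in N^3$ formed by
\begin{equation}\label{eq:triples}
 (x,\ \kappa,\ a\kappa a^{-1})\ \text{ for }\kappa\in\cK\cup\{x_-\},
 \qquad\text{and}\qquad (x_+,\ \omega x_+\omega^{-1},\ \omega^2x_+\omega^{-2}).
\end{equation}
This list does not depend on $\rho_0$. For an equivariant homomorphism $v:N\to\fg$, set
$$
 S(v)=\sum_{(\ell_1,\ell_2,\ell_3)}\ \sum_{i\in\ZZ/3}\big\la Y(\ell_i),[v(\ell_{i+1}),v(\ell_{i+2})]\big\ra ,
$$
where the first sum runs over the list.

\begin{lem}\label{lem:positive}
Suppose that $v(x)=\qj\otimes X_1+\qk\otimes X_2$, with $X_1,X_2$ hermitian. Then
$$
 S(v)\ \geq\ |v(x)|^2+\frac13\sum_{\kappa\in\cK}\big|[y,v(\kappa)]\big|^2 .
$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:Y}, $Y$ vanishes on $\cK\cup\{x_-\}$, and $Y(x_+)=2y$. So a triple of the first kind contributes
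$$
 \la y,[w,\Ad\rho_0(a)w]\ra=\la[y,w],\Ad\rho_0(a)w\ra,\qquad w=v(\kappa).
$$
The eigenvalues of $\ad y$ lie in $\{0,\pm i,\pm2i\}$. Decompose $w=w_0+w_1+w_2$ accordingly. By \eqref{eq:exp}, the contribution equals
$$
 \sin(\pi/6)\,|w_1|^2+2\sin(\pi/3)\,|w_2|^2\ \geq\ \tfrac13\big(|w_1|^2+4|w_2|^2\big)=\tfrac13\big|[y,w]\big|^2 .
$$
For $\kappa=x_-$ we have $w=2\qk\otimes X_2$ and $[y,w]=4\qi\otimes X_2$, so this lower bound is $\frac{32}{3}\tr X_2^2$.

On the last triple, $v$ takes the values $2\qj\otimes X_1$, $2\qk\otimes X_1$, $2\qi\otimes X_1$, and $Y$ takes the values $2\qj\otimes1$, $2\qk\otimes1$, $2\qi\otimes1$. Since $[\qk\otimes X_1,\qi\otimes X_1]=2\qj\otimes X_1^2$, and cyclically, each of the three terms equals $32\tr X_1^2$. The result follows from $|v(x)|^2=2\tr X_1^2+2\tr X_2^2$.
\end{proof}

\subsection{Borromean surgeries}\label{sec:borromean}

Let $\Sigma$ be a disc with three holes, based at a point of its outer boundary. Let $\alpha_i$ be the standard arc from the base point to the $i$-th hole, and let $\ell_i$ be the corresponding positive loop around that hole.

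Let $\beta$ be the commutator of the Dehn twists about two standard curves, enclosing the holes $\{1,2\}$ and $\{2,3\}$ respectively. This is the pure braid whose closure is the Borromean rings. For $n\geq1$, write $\beta^n(\alpha_i)\simeq\lambda_i\alpha_i$ with $\lambda_i\in\pi_1(\Sigma)$. The linking numbers of $\beta$ vanish. Its triple linking number is $\pm1$, and this invariant is cyclically symmetric \cite{Mi1} and additive under composition of such braids. In other words,
\begin{equation}\label{eq:milnor}
 \lambda_i\equiv(\ell_{i+1}\ell_{i+2}\ell_{i+1}^{-1}\ell_{i+2}^{-1})^{\varepsilon n},\qquad i\in\ZZ/3,
\end{equation}
modulo the third term of the lower central series of $\pi_1(\Sigma)$, where $\varepsilon=\pm1$ does not depend on $i$.

The handlebody $H=\Sigma\times[0,1]$ has meridians $m_i=\partial(\alpha_i\times[0,1])$. Let $\psi$ be the homeomorphism of $\partial H$ which is $\beta^n$ on $\Sigma\times\{1\}$ and the identity elsewhere. We place the loops $\ell_i$ in $\Sigma\times\{1\}$, so that $\psi(m_i)=\lambda_im_i$.

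Take one copy of $H$ for each triple in \eqref{eq:triples}. Embed these copies in the standard oriented way in disjoint small balls of $E_1$, and join them to the base point. Pushing a handle across $K_1$ multiplies the corresponding class $\ell_i\in\G_{K_1}$ by a conjugate of a meridian or of its inverse. Any conjugate can be obtained, and the isotopy class of the handlebodies in $S^3$ does not change. Since these conjugates generate $\G_{K_1}$, we can arrange that the loops $(\ell_1,\ell_2,\ell_3)$ of each copy represent the triple assigned to it.

Now remove each handlebody and glue it back by $\psi$. The map $\psi$ is a product of Dehn twists about curves in $\Sigma\times\{1\}$. These curves bound discs in the complement of the handlebodies in $S^3$, so the twists extend over that complement. Hence the new manifold is again $S^3$, and $K_1$ becomes a knot $K_2=K_2(n)$.

Let $\Pi$ be the fundamental group of $E_1$ with the interiors of the handlebodies removed. Then
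$$
 \G_{K_1}=\Pi/\la\!\la m_i\ra\!\ra,\qquad \G_{K_2}=\Pi/\la\!\la\lambda_im_i\ra\!\ra ,
$$
where the relators range over all the handlebodies. The kernel $\tilde N$ of $\Pi\to\G_{K_1}\to\G$ contains all the $m_i$ and $\ell_i$. So we also get an epimorphism $\G_{K_2}\to\G$.

\subsection{The second order obstruction}\label{sec:obstruction}

Put $u_1=(2\Ad e^{-2}-\Ad e^{-1})u_0\in W$. Write $u_1=c_1\qj+c_2\Ad(e)\qj$, and let $C=|c_1|+|c_2|$. Fix an integer $n>C$. This choice involves neither $r$ nor $\rho_0$.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
We show that $K_2=K_2(n)$ has the stated property. Kawauchi's theorem and Lemma \ref{lem:perfect} then give a hyperbolic knot with the same property.

Suppose that the property fails at an irreducible framed representation $\rho_0$. By the curve selection lemma \cite[\S3]{Mi2}, there is a real analytic arc $\rho_t\in R(\G_{K_2},\SU(r))$, starting at $\rho_0$, which does not factor through $\G$ for $t>0$. We view $\rho_t$ as a representation of $\Pi$.

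\smallskip
\noindent\emph{Step 1. Leading terms.} Let $k\geq1$ be the largest integer such that $\rho_t(\gamma)=1+O(t^k)$ for all $\gamma\in\tilde N$. Write
$$
 \rho_t(\gamma)=1+t^kv(\gamma)+O(t^{k+1}),\qquad\gamma\in\tilde N .
$$
Then $v:\tilde N\to\fg$ is a non-zero homomorphism, equivariant under conjugation by $\Pi$. We have $\rho_t(m_i)=\rho_t(\lambda_i)^{-1}$, and triple commutators in $\tilde N$ are sent to $1+O(t^{3k})$. So \eqref{eq:milnor} gives
\begin{equation}\label{eq:meridians}
 \rho_t(m_i)=1-\varepsilon n\,t^{2k}\,[v(\ell_{i+1}),v(\ell_{i+2})]+O(t^{2k+1}).
\end{equation}
In particular $v(m_i)=0$. Hence $v$ descends to a non-zero equivariant homomorphism $v:N\to\fg$.

\smallskip
\noindent\emph{Step 2. Computing $\rho_t(\xi)$ from the $2$-cell.} Put the presentation complex of \eqref{eq:relator} in general position with respect to the handlebodies, viewed as thin neighbourhoods of their spines. Its $1$-cells miss them and define lifts $e,x\in\Pi$. The cell $\Delta$ meets them in meridian discs. Therefore the word $\xi$, evaluated on these lifts, satisfies
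$$
 \xi=\prod_p h_p\,m_{(p)}^{\epsilon_p}\,h_p^{-1}\quad\text{in }\Pi .
$$
Here $p$ runs over the intersection points of $\Delta$ with the cores of the handles, $m_{(p)}$ is the meridian of the handle met at $p$, and $\epsilon_p$ is the sign of $p$. The loop $h_p$ reaches $p$ along $\Delta$ and returns along the handlebody.

For a fixed handle with core $\ell_i$, and for $w\in\fg$, consider the sum of $\epsilon_p\la y_0,\Ad\rho_0(h_p)w\ra$ over the points $p$ on that handle. By the definition of twisted intersection numbers, it equals $(\Delta\otimes y_0)\cdot(\ell_i\otimes w)=\la Y(\ell_i),w\ra$, up to a sign that depends only on orientation conventions. Together with \eqref{eq:meridians}, this gives
\begin{equation}\label{eq:first}
 \log\rho_t(\xi)=t^{2k}z+O(t^{2k+1}),\qquad \la y_0,z\ra=\pm\,n\,S(v).
\end{equation}

\smallskip
\noindent\emph{Step 3. Computing $\rho_t(\xi)$ from the word.} Since $e^{12}\in\tilde N$, we can define
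$$
 \delta_t=\tfrac1{12}\log\rho_t(e^{12})=t^k\delta+O(t^{k+1}),\qquad\delta=\tfrac1{12}v(e^{12}).
$$
The matrix $\rho_t(e)\exp(-\delta_t)$ commutes with $\delta_t$ and has order dividing $12$. So it stays in the conjugacy class of $\rho_0(e)$. We conjugate $\rho_t$ by an analytic path starting at the identity, which changes neither $k$, $v$ nor $z$. In this way we may assume that
$$
 \rho_t(e)=\rho_0(e)\exp(\delta_t),\qquad\text{with $\delta_t$ commuting with $\rho_0(e)$.}
$$

Put $E=\Ad\rho_0(e)$ and $L_t=\log\rho_t(x)=t^kv(x)+O(t^{k+1})$. Then
$$
 \log\rho_t(e^jxe^{-j})=E^j\big(L_t+j\,t^{2k}[\delta,v(x)]\big)+O(t^{2k+1}).
$$
The Baker--Campbell--Hausdorff formula, applied to \eqref{eq:relator}, yields
\begin{equation}\label{eq:second}
 \log\rho_t(\xi)=(1-E+E^2)L_t+t^{2k}\big((2E^2-E)[\delta,v(x)]+b\big)+O(t^{2k+1}),
\end{equation}
where $b$ is a linear combination of brackets $[E^iv(x),E^jv(x)]$.

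By \eqref{eq:first}, the coefficient of $t^k$ in \eqref{eq:second} vanishes. So $v(x)$ lies in the kernel of $1-E+E^2$. The eigenvalues of $\rho_0(e)$ are $\exp(\pm i\pi/6)$ on $\CC^2\otimes\CC^d$, and $1$ on its complement. Hence this kernel consists of the elements $\qj\otimes X_1+\qk\otimes X_2$ with $X_1,X_2$ hermitian, and Lemma \ref{lem:positive} applies to $v$.

The bracket of two elements of this kernel is fixed by $E$, so $b$ is orthogonal to $y_0$. The operator $1-E+E^2$ is normal and kills $y_0$, so its image is also orthogonal to $y_0$. Pairing \eqref{eq:second} with $y_0$, we obtain
$$
 \la y_0,z\ra=\la u_1\otimes1,[\delta,v(x)]\ra=\la[u_1\otimes1,\delta],v(x)\ra .
$$
Now $u_1\otimes1=c_1y+c_2Ey$, and $|[Ey,\delta]|=|[y,\delta]|$ because $E\delta=\delta$. Thus
\begin{equation}\label{eq:bound}
 |\la y_0,z\ra|\leq C\,\big|[y,v(e^{12})]\big|\,|v(x)| .
\end{equation}

\smallskip
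\noindent\emph{Step 4. Conclusion.} Since $e^{12}\in\cK$, Lemma \ref{lem:positive} shows that the right-hand side of \eqref{eq:bound} is at most $C\,S(v)$, and that $S(v)\geq0$. By \eqref{eq:first} we get $n\,S(v)\leq C\,S(v)$, so $S(v)=0$.

Using Lemma \ref{lem:positive} again, $v(x)=0$ and each $v(\kappa_j)$ commutes with all the $\Ad\rho_0(g_l)\,y$. By \eqref{eq:exp}, it commutes with all the $\rho_0(g_l\qj g_l^{-1})$, and these generate $\rho_0(\G)$. As $\rho_0$ is irreducible and $v(\kappa_j)$ is traceless, $v(\kappa_j)=0$. So $v$ vanishes on a set of normal generators of $N$. Hence $v=0$, contradicting Step 1.
\end{proof}

\section{Spherical linkages}\label{sec:linkages}

A \emph{frame} is a homomorphism $\phi:I\to\SU(2)$ conjugate to the inclusion. The map $\phi\mapsto(\phi(\qi),\phi(\qj))$ identifies frames with orthonormal pairs in $\RR^3=\mathfrak{su}(2)$.

A \emph{linkage} $\cL$ consists of an index set $\{0,\ldots,s\}$ and a set of \emph{joints} $(\alpha,g;\beta,h)$, where $\alpha,\beta$ are indices and $g,h\in I$ have order $4$. It is \emph{connected} if the joints make the index set into a connected graph. Its \emph{realization space} $|\cL|$ is the space of tuples of frames $(\phi_0,\ldots,\phi_s)$ such that $\phi_0$ is the inclusion and $\phi_\alpha(g)=\phi_\beta(h)$ for every joint.

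\begin{prop}\label{prop:linkage}
Every algebraic compactum $Z$ is homeomorphic to an open subset of $|\cL|$, for some connected linkage $\cL$.
\end{prop}

\begin{proof}
By Section \ref{sec:rep}, we may take $Z$ to be a compact open subset of
$$
 V=\{x\in\RR^m\mid f_j^+(x)=f_j^-(x)\text{ for all }j\},
$$
where the $f_j^\pm$ are finitely many polynomials with non-negative integer coefficients.

The group $I$ contains an element $\mathbf u=b_1\qi+b_2\qj+b_3\qk$ of order $4$ with $b_1b_2b_3\neq0$. We take affine coordinates on the projective plane of $\RR^3$ by writing $(\!(X,Y)\!)=b_1X\qi+b_2Y\qj+b_3\qk$. Then $\qk$ is the origin, $\mathbf u=(\!(1,1)\!)$, and $\qi,\qj$ are the horizontal and vertical points at infinity. Representing lines by normal vectors, both the join of two points and the meet of two lines are given by the cross product.

We build a finite set $\cP$ of nowhere vanishing polynomial maps $\RR^m\to\RR^3$. We start with $\qi,\qj,\qk,\mathbf u$ and the $(\!(x_i,0)\!)$. We then repeatedly adjoin the cross product of two members that are linearly independent at every point of $\RR^m$. First we adjoin the axes, the diagonal and its point at infinity.

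Say that a polynomial $f$ has been constructed if $\cP$ contains a vector representing the point $(\!(f,0)\!)$. Horizontal and vertical lines, together with the axes and the diagonal, allow us to pass from $f$ and $g$ to the point $(\!(f,g)\!)$, and back. In particular, we can construct $0$ and $1$. If $f$ and $g$ have been constructed, then:
\begin{itemize}
\item the line of slope one through $(\!(0,g)\!)$ meets the line $X=f$ at $(\!(f,f+g)\!)$;
\item the line through $(\!(0,0)\!)$ and $(\!(1,g)\!)$ meets the line $X=f$ at $(\!(f,fg)\!)$.
\end{itemize}
In all these steps, the two points or lines involved are distinct for every real value of $x$. So after finitely many steps, all the $f_j^\pm$ have been constructed.

The indices of $\cL$ are $0$ and the ordered pairs $(p,q)$ of members of $\cP$ that are orthogonal at every point of $\RR^m$. Every member of $\cP$ occurs in such a pair. For $x\in\RR^m$, let $\phi^x_{(p,q)}$ be the frame given by the unit vectors of $p(x)$ and $q(x)$, and let $\phi^x_0$ be the inclusion. The joints are all the $(\alpha,g;\beta,h)$ such that $\phi^z_\alpha(g)=\phi^z_\beta(h)$ for every $z\in Z$. The four initial constants lie in $I$, and every other member of $\cP$ is orthogonal to an earlier one. So $\cL$ is connected.

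The map $z\mapsto\phi^z$ is a continuous injection of the compact space $Z$ into $|\cL|$. It remains to see that its image is open. Let $\phi\in|\cL|$ be close to $\phi^z$. Because of the joints, $\phi$ assigns a well defined unit vector $p'$ to each $p\in\cP$. The four initial constants are unchanged, and orthogonal pairs remain orthogonal.

The vector assigned to $(\!(x_i,0)\!)$ is orthogonal to $\qj$. So it is the unit vector of $(\!(x'_i,0)\!)$, for some $x'\in\RR^m$ close to $z$. Now suppose that $p'$ and $q'$ are the unit vectors of $p(x')$ and $q(x')$. Then $(p\times q)'$ is orthogonal to both and close to its value at $z$, so it is the unit vector of $(p\times q)(x')$. By induction, $\phi=\phi^{x'}$.

Finally, the unit vectors representing $(\!(f_j^+,0)\!)$ and $(\!(f_j^-,0)\!)$ agree on $Z$ up to a constant sign, so they are related by a joint. Hence $x'\in V$. Since $Z$ is open in $V$, we have $x'\in Z$.
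\end{proof}

\section{Character varieties of fixed rank}\label{sec:fixed}

\begin{thm}\label{thm:fixed}
Fix $r\geq2$. A non-empty space $Z$ is an algebraic compactum if and only if, for some hyperbolic knot $K\subset S^3$, it is homeomorphic to a union of connected components of $\cY_r(\G_K)$ contained in $\cY_r^*(\G_K)$.
\end{thm}

\begin{proof}
One implication is Proposition \ref{prop:necessary}. For the other, take $\cL$ as in Proposition \ref{prop:linkage}.

Embed $\SU(2)$ in $\SU(r)$ as the upper left block. Let $\Phi\subset\SU(r)$ be generated by $\qi$ and the signed permutation matrices of determinant one. This group is finite, acts irreducibly, and is generated by $\qi$ and the conjugates of $\qj$ in $\Phi$.

Let $I_0=I\subset\Lambda$, and let $I_1,\ldots,I_s$ be further copies of $I$. Define $\G$ as the quotient of
$$
 (\Lambda*_{Q_8}\Phi)*I_1*\cdots*I_s
$$
which identifies $g\in I_\alpha$ with $h\in I_\beta$ for each joint $(\alpha,g;\beta,h)$. The normal closure of $\qj$ contains $\Lambda$ and $\Phi$. It also contains each $I_\alpha$, because $\cL$ is connected. So $\G$ is a framed group.

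Each $\phi\in|\cL|$ gives an irreducible framed representation $\rho_\phi$, which is standard on $\Lambda$ and $\Phi$ and equals $\phi_\alpha$ on $I_\alpha$. Since $\Phi$ is irreducible, the resulting map $|\cL|\to\cY^*_r(\G)$ is injective.

We check that its image is open. Let $\rho$ be close to $\rho_\phi$. By local rigidity, we may assume that $\rho$ is the inclusion on $\Phi$. Also by local rigidity, each of the groups $D$ and $I_\alpha$ acts as its standard representation, up to conjugacy, on the $(-1)$-eigenspace of its central involution, and trivially on the orthogonal complement. Squaring the joint relations and using connectedness, we see that all these involutions equal $\qi^2\in\Phi$. So all these groups act through the upper left block, and the $I_\alpha$ act by frames. The actions of $I_0$ and $D$ are the standard ones, because they are so on the irreducible subgroup $Q_8$. Hence $\rho=\rho_{\phi'}$ for some $\phi'\in|\cL|$.

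By Theorem \ref{thm:rigidity}, the image of $Z$ is open in $\cY_r(\G_K)$ for some hyperbolic knot $K$. It is also compact, so it is a union of connected components.
\end{proof}

\section{Character varieties of all ranks}\label{sec:all}

\subsection{From perfect groups to knots}

\begin{thm}\label{thm:transfer}
For every finitely presented perfect group $\Theta$ there is a hyperbolic knot $K\subset S^3$ with open embeddings $\cY^*_n(\Theta)\hookrightarrow\cY^*_{2n}(\G_K)$ for all $n\geq1$.
\end{thm}

\begin{proof}
Let $\G$ be the quotient of $\Theta*\Lambda$ by the relations saying that $\Theta$ commutes with $\qi$ and with $\qj\Theta\qj^{-1}$. It is finitely presented. Killing $\qj$ kills $\Lambda$ and makes the image of $\Theta$ abelian, hence trivial. So $\G$ is a framed group.

Given $\sigma:\Theta\to\SU(n)$, we define a framed representation $\hat\sigma$ of $\G$ on $\CC^2\otimes\CC^n=\CC^n\oplus\CC^n$. The group $\Lambda$ acts on the factor $\CC^2$, and $\Theta$ acts by $\sigma\oplus1$ on the two eigenspaces of $\qi$. The matrices commuting with $\hat\sigma(Q_8)$ are those of the form $1\otimes A$, and they commute with all of $\hat\sigma(\Lambda)$. It follows that $\hat\sigma$ is irreducible when $\sigma$ is. It also follows that $\sigma\mapsto\hat\sigma$ induces an injection $\cY_n(\Theta)\to\cY_{2n}(\G)$, which is an embedding by compactness.

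Let $\rho$ be close to $\hat\sigma$. After a small conjugation, $\rho=\hat\sigma$ on $Q_8$. On each of $I$ and $D$, the representation $\rho$ is conjugate to $\hat\sigma$, by a matrix which must then commute with $\hat\sigma(Q_8)$. So $\rho=\hat\sigma$ on $\Lambda$. Since $\Theta$ commutes with $\qi$, it acts by $\sigma'\oplus\sigma''$, with $\sigma'$ close to $\sigma$ and $\sigma''$ close to the trivial representation. By Lemma \ref{lem:perfect}, $\sigma''$ is trivial. Thus $\rho=\hat\sigma'$, and the embedding is open. Theorem \ref{thm:rigidity} completes the proof.
\end{proof}

\subsection{A universal group}

We now encode every linkage in a representation of one fixed group. The frames will be stored along the rows and columns of a finite grid, and each joint will be imposed where a row meets a column.

\begin{prop}\label{prop:universal}
There is a finitely presented perfect group $\Theta$ with the following property. For every linkage $\cL$ with indices $0,\ldots,s$, and every prime $p>s$, the space $|\cL|$ is homeomorphic to an open subset of $\cY^*_{2(p^3-1)}(\Theta)$.
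\end{prop}

\begin{proof}
\emph{The group.} Let $A=\ZZ^3\rtimes\SL(3,\ZZ)$, for the contragredient action. This group is finitely presented and perfect, and it has property (T) \cite[Chapter 1]{BHV}. Let $t_1,t_2\in\SL(3,\ZZ)$ be the elementary matrices that add the third coordinate to the first and to the second, respectively.

A \emph{type} is a tuple $\tau=(i,g;j,h)$ with $i,j\in\{0,1,2\}$ and $g,h\in I$. The group $\Theta$ is generated by $A$ and by finitely many copies of $I$, which we call \emph{registers}. There are three registers $F_0,F_1,F_2$, and four registers $P_\tau,P'_\tau,Q_\tau,Q'_\tau$ for each type $\tau$. We write $F(c)$ for the element $c\in I$ in the register $F$. The relations are as follows.
\begin{enumerate}
\item All registers commute with $\ZZ^3$.
\item $F_0$ commutes with $A$, $F_1$ commutes with $t_2$, and $F_2$ commutes with $t_1$.
\item For each type $\tau=(i,g;j,h)$ and each $c\in I$,
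$$
 F_i(c)=P_\tau(c)P'_\tau(c),\qquad F_j(c)=Q_\tau(c)Q'_\tau(c),\qquad P_\tau(g)=Q_\tau(h).
$$
\end{enumerate}
This group is finitely presented. It is perfect, being generated by perfect subgroups.

\smallskip
\emph{The representations.} Let $\Omega=\FF_p^3-\{0\}$, and consider the space $\bigoplus_{w\in\Omega}\CC^2$. We let $b\in\ZZ^3$ act on the summand at $w$ by the scalar $\exp(2\pi i\,b\cdot w/p)$. The group $\SL(3,\ZZ)$ permutes the summands, and $F_0$ acts on each of them by the inclusion. The summands carry distinct characters of $\ZZ^3$ and are permuted transitively. So this representation of $A\times F_0$ is irreducible.

Define subsets $\Omega_\tau\subset\Omega$, depending only on $\cL$ and $p$, by the following rules.
\begin{itemize}
\item For each joint $(\alpha,g;\beta,h)$, put $(\alpha,\beta,1)$ in $\Omega_{(1,g;2,h)}$.
\item For each index $\alpha$ and each $g\in\{\qi,\qj\}$, put $(\alpha,\alpha,1)$ in $\Omega_{(1,g;2,g)}$.
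\item For each $g\in\{\qi,\qj\}$, put $(0,0,1)$ in $\Omega_{(0,g;1,g)}$.
\end{itemize}

Let $\phi\in|\cL|$. For each index $\alpha$, we let $F_1$ act by $\phi_\alpha$ at the points $(\alpha,*,1)$, and we let $F_2$ act by $\phi_\alpha$ at the points $(*,\alpha,1)$. At all other points they act trivially. Now let $\tau=(i,g;j,h)$. At points of $\Omega_\tau$, the registers $P_\tau,Q_\tau$ act as $F_i,F_j$, and $P'_\tau,Q'_\tau$ act trivially. At the remaining points, the roles of the primed and unprimed registers are exchanged.

All the relations hold, so we obtain an irreducible unitary representation $\sigma_\phi$ of $\Theta$. It has determinant one because $\Theta$ is perfect. By Schur's lemma applied to $A\times F_0$, the map $\phi\mapsto[\sigma_\phi]$ is injective.

\smallskip
\emph{Openness.} Let $\sigma$ be close to $\sigma_\phi$. By local rigidity, we may assume that $\sigma=\sigma_\phi$ on $A\times F_0$. By (1), each register preserves each summand. By local rigidity for $I$, it acts trivially wherever it did so under $\sigma_\phi$, and by a frame at the other points.

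By (2), $F_1$ acts by a single frame $\phi'_\alpha$ at all the points $(\alpha,*,1)$, and $F_2$ acts by a single frame $\phi''_\alpha$ at all the points $(*,\alpha,1)$. By (3), the remaining registers are determined by $F_0,F_1,F_2$ through the same rule as before, and $F_i(g)=F_j(h)$ at every point of $\Omega_{(i,g;j,h)}$. These equalities say that $\phi'_\alpha=\phi''_\alpha$, that $\phi'_0$ is the inclusion, and that $\phi'$ satisfies all the joints. So $\sigma=\sigma_{\phi'}$ with $\phi'\in|\cL|$.
\end{proof}

\begin{thm}\label{thm:one-knot}
There is a hyperbolic knot $K\subset S^3$ with the following property. For every algebraic compactum $Z$ and every sufficiently large prime $p$, the space $Z$ is homeomorphic to a union of connected components of $\cY_{4(p^3-1)}(\G_K)$ consisting of irreducible representations.
\end{thm}

\begin{proof}
Let $K$ be the knot that Theorem \ref{thm:transfer} associates with the group $\Theta$ of Proposition \ref{prop:universal}. Choose $\cL$ for $Z$ as in Proposition \ref{prop:linkage}. For all large primes $p$, we have open embeddings
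$$
 Z\hookrightarrow|\cL|\hookrightarrow\cY^*_{2(p^3-1)}(\Theta)\hookrightarrow\cY^*_{4(p^3-1)}(\G_K).
$$
The image of $Z$ is compact, so it is also closed in $\cY_{4(p^3-1)}(\G_K)$.
\end{proof}

\section{Homological and homotopical consequences}\label{sec:homology}

\begin{cor}\label{cor:topology}
Let $K$ be the knot of Theorem \ref{thm:one-knot}. For each object listed below, the corresponding statement holds for infinitely many $r$.
\begin{enumerate}
\item A given closed connected smooth manifold is homeomorphic to a connected component of $\cY_r(\G_K)$.
\item A given finitely presented group is the fundamental group of a connected component of $\cY_r(\G_K)$.
\item A given non-empty finite simplicial complex is a retract of $\cY_r(\G_K)$. In particular, its integral homology is a direct summand of $H_*(\cY_r(\G_K);\ZZ)$.
\end{enumerate}
The same statements hold for any fixed $r\geq2$, with a hyperbolic knot depending on the given object.
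\end{cor}

\begin{proof}
By Nash's theorem \cite{Na}, a closed connected smooth manifold is diffeomorphic to a component of a real algebraic set. So (1) follows from Theorem \ref{thm:one-knot}. Statement (2) follows from (1), since every finitely presented group is the fundamental group of a closed $4$-manifold.

For (3), embed the complex in a Euclidean space and take a smooth regular neighbourhood. The complex is a retract of the double of this neighbourhood, which is a closed manifold. A non-empty open and closed subset of a space is a retract of it, so (3) follows. For fixed $r$, use Theorem \ref{thm:fixed} instead.
\end{proof}

\begin{rem}
Taking $Z$ to be a point, we get a hyperbolic knot group with irreducible representations of arbitrarily large rank that are locally rigid in $\SU(r)$, although the meridian is free to vary. For $r=2$, Theorem \ref{thm:fixed} gives isolated points of $\cY_2(\G_K)$. Each of them lies on a positive-dimensional component of $\cX_2(\G_K)$.
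\end{rem}

Our theorems prescribe a union of components of $\cY_r(\G_K)$ and say nothing about the other components. We do not know how simple a knot as in Theorem \ref{thm:one-knot} can be. In particular, we leave open whether the figure eight knot, or even every hyperbolic knot, has this property.

\end{document}
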